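\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{fullpage}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}} \def\Q{{\mathbb Q}} \def\P{{\mathbb P}} \def\E{{\mathbb E}}
\def\cV{\mathcal V} \def\cE{\mathcal E} \def\cL{\mathcal L} \def\cB{\mathcal B}
\def\cP{\mathcal P} \def\cS{\mathcal S}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\area}{area}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}

\begin{document}

\title{Large Prime Factors of Binary Quartic Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every irreducible binary quartic form $F$ takes values $F(a,b)$, with $a^2+b^2\le B^2$, that have a prime factor larger than $B^{2+c}$, where $c=c(F)>0$. This gives a power gain over the level of distribution $B^2$ in Chebyshev's problem for these forms. Such values account for a positive proportion of the divisor sum of $F$. The proof uses no estimates for Kloosterman sums. It rests on a bound, sharp up to a constant, for the concentration of the divisors of a random integer with twice the usual number of prime factors.
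\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the largest prime factor of the values of a binary form. Let $F\in\Z[x,y]$ be a form that is irreducible over $\Q$, let $P^+(n)$ denote the largest prime factor of $n$, and let
\[
\cV(B)=\{(a,b)\in\Z^2 : \gcd(a,b)=1,\ a^2+b^2\le B^2\}.
\]
We ask how large $P^+(F(v))$ can be for $v\in\cV(B)$. Our approach is to weight each value by a divisor function, and to compare its small prime factors with independent random primes.

The question in one variable goes back to Chebyshev. For an irreducible polynomial $f$ of degree at least $2$, let $P_x$ be the largest prime factor of $\prod_{n\le x}f(n)$. One can count the multiples of $d$ among the values $f(n)$ as long as $d\le x$, and the difficulty is to make $P_x$ substantially larger than $x$. Following Erd\H{o}s \cite{Erdos} and Erd\H{o}s and Schinzel \cite{ES}, Tenenbaum \cite{Ten} proved that
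\[
P_x>x\exp\left((\log x)^{2-\log 4-o(1)}\right).
\]
A bound $P_x>x^{1+c}$ was obtained by Hooley \cite{Hoo67} for $n^2+1$, by Heath-Brown \cite{HB} for $n^3+2$, by Dartyge and Maynard \cite{DM} for cyclic and dihedral quartics, and by Ermoshin \cite{Erm} for monic cubics. Very recently, Hu \cite{Hu} and Lee \cite{Lee} proved it for every $f$. All these power gains come from exponential sums over the roots of $f$ to moduli slightly larger than $x$.

For binary forms, the role of $x$ is played by $B^2$. Greaves \cite{Gre} showed that the values $F(v)$ have level of distribution $B^{2-\epsilon}$, and so Chebyshev's argument gives prime factors of size $B^{2-\epsilon}$. The exponent $2$ cannot be improved for quadratic forms. For cubic forms, the theorem of Heath-Brown and Moroz \cite{HBM} on prime values gives the exponent $3$. Quartic forms are the first remaining case. Here $B^2$ is the square root of the size of the values, and one has to rule out that $F(v)$ is nearly always a prime of size $B^{2+o(1)}$ times an integer of the same size. The results in one variable only reach $B^{1+c}$. To our knowledge, no exponent larger than $2$ was known for any irreducible quartic form.

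Our main theorem gives such an exponent for all of them. We write $\tau(n)$ for the number of positive divisors of $n$.

\begin{thm}\label{thm:main}
Let $F\in\Z[x,y]$ be a quartic form that is irreducible over $\Q$. There is a constant $c=c(F)>0$ such that, for $B$ large,
\begin{equation}\label{eq:large}
\sum_{\substack{v\in\cV(B)\\ P^+(F(v))>B^{2+c}}}\tau(F(v))\gg_F B^2\log B
\end{equation}
and
\begin{equation}\label{eq:small}
\sum_{\substack{v\in\cV(B)\\ P^+(F(v))\le B^{2-c}}}\tau(F(v))\gg_F B^2\log B.
\end{equation}
Each of the two sums has at least $B^2(\log B)^{1-\log4-o(1)}$ terms.
\end{thm}

The complete divisor sum has order $B^2\log B$, by the work of Daniel \cite{Dan}. Thus both bounds have the right order of magnitude. The second may be compared with the theorem of Balog, Blomer, Dartyge and Tenenbaum \cite{BBDT} that $P^+(F(v))\le B^{2+\epsilon}$ for a positive proportion of the pairs $v$, counted without weights.

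By the pigeonhole principle, every residue class modulo a prime $p$ can be written as $a/b$ with $|a|,|b|\le\sqrt p$. Applying \eqref{eq:large} to the form $y^4f(x/y)$, we see that the roots of a quartic infinitely often do better by a power of $p$.

\begin{cor}
Let $f\in\Z[t]$ be irreducible of degree $4$. There is a constant $c'>0$ such that, for infinitely many primes $p$, the polynomial $f$ has a root $a/b$ modulo $p$ with $|a|,|b|\le p^{1/2-c'}$.
\end{cor}

The proof starts from Erd\H{o}s's observation that values without a large prime factor must be compensated, in Chebyshev's identity, by values with a very large one. As in \cite{Erdos,ES,Ten}, we find values of the first kind by asking for a divisor close to the level, so that $|F(v)|=de$ with $d,e\asymp B^2$. The set produced in this way may have density zero, which is why the classical argument gains less than a power. However, both $d$ and $e$ lie at the level of distribution, a symmetry that also underlies \cite{Dan}. This lets us show that both usually factor like typical integers, so that $F(v)$ has twice the usual number of prime factors. Such values are typical for the weight $\tau(F(v))$, and we run Chebyshev's argument with a truncation of this weight.

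To pass from factorizations to values we need to bound Hooley's function \cite{Hoo79},
\[
\Delta(m)=\max_u\#\{d\mid m : u<\log d\le u+1\}.
\]
Any unbounded loss at this step would destroy the power gain. We prove in Theorem \ref{thm:flat} that $\Delta(m)\ll\tau(m)/\log m$ in mean square for the relevant integers. We use the recursion for moments, one prime at a time, that was introduced by Maier and Tenenbaum \cite{MT} (see also \cite{HT} and Koukoulopoulos and Tao \cite{KT}). We apply it separately to each frequency band of the distribution of the divisors, and then ten moments are enough.

\subsection{Forms of higher degree}

Our argument does not treat forms of degree larger than $4$. For these, the complementary divisor $e$ is far beyond the level of distribution, and we cannot show that it has small prime factors. In degree $4$, we have not computed $c(F)$, and we do not prove that $P^+(F(v))>B^{2+c}$ for a positive unweighted proportion of the pairs.

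\subsection{Organization of the paper}

Section \ref{sec:averages} collects the estimates for averages over $\cV(B)$. In Section \ref{sec:random} we introduce the random model and bound the concentration of divisors. In Section \ref{sec:balanced} we show that the values with a balanced factorization carry a positive proportion of the divisor sum. We prove Theorem \ref{thm:main} in Section \ref{sec:extreme}.

\section{Averages over the values of the form}\label{sec:averages}

We may assume that the coefficients of $F$ are coprime. From now on, implied constants may depend on $F$. We put
\[
X=B^2,\qquad \cV=\cV(B),\qquad n(v)=|F(v)|,
\]
and we fix $C_0\ge1$ such that $1\le n(v)\le C_0|v|^4$ for all nonzero $v\in\Z^2$. A vector is \emph{primitive} if its coordinates are coprime. As usual, $\omega(n)$ is the number of distinct prime factors of $n$, and $\rad(n)$ is their product.

Let $\varrho(k)$ be the number of zeros of $F$ in $\P^1(\Z/k\Z)$. This function is multiplicative, it satisfies $\varrho(p^a)\ll1$, and $\varrho(p)\le4$. A zero $(a_0:b_0)$ defines a lattice $\Lambda=\Z(a_0,b_0)+k\Z^2$ of index $k$, which we call a \emph{root lattice}. The form $F$ is divisible by $k$ on $\Lambda$, and each primitive $v$ with $k\mid n(v)$ lies in exactly one root lattice of index $k$. For squarefree $k$ we put
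\[
g(k)=\prod_{p\mid k}\frac{\varrho(p)}{p+1}.
\]

For all but finitely many $p$, $\varrho(p)$ is the number of prime ideals of norm $p$ in the quartic field defined by $F$. The prime ideal theorem gives
\begin{equation}\label{eq:PIT}
\sum_{p\le y}\frac{\varrho(p)}p=\log\log y+b_F+O\left(\frac1{(\log y)^2}\right),
\end{equation}
and a comparison with the Dedekind zeta function gives
\begin{equation}\label{eq:dedekind}
\sum_{k\le Y}\mu^2(k)\varrho(k)\sim c_FY,\qquad \sum_{k\le Y}\mu^2(k)g(k)\asymp\log Y,
\end{equation}
with $c_F>0$. We also use the standard bound \cite[Theorem 01]{HT}
\begin{equation}\label{eq:HT}
\sum_{k\le Y}f(k)\ll\frac Y{\log Y}\exp\Bigg(\sum_{p\le Y}\frac{f(p)}p\Bigg)
\end{equation}
for multiplicative functions with $0\le f(p^a)\ll1$. In particular, $\sum_{k\le Y}\varrho(k)\ll Y$.

\begin{lem}\label{lem:convex}
Let $K$ be a bounded convex set containing the origin, and let $k\ge1$. The number of primitive $v\in K$ with $k\mid n(v)$ is $\ll\varrho(k)\left(\area(K)/k+1\right)$.
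\end{lem}

\begin{proof}
Let $\Lambda$ be a root lattice of index $k$ with $N$ points in $K$. If these points are collinear, at most two of them are primitive. Otherwise their convex hull splits into at least $N-2$ lattice triangles, each of area at least $k/2$.
\end{proof}

The next lemma is Greaves's level of distribution \cite{Gre}. We include the short proof.

\begin{lem}\label{lem:level}
For $1\le D\le X$ and $\epsilon>0$, we have
\[
\sum_{k\le D}\mu^2(k)\left|\#\{v\in\cV : k\mid n(v)\}-\frac6\pi Xg(k)\right|\ll_\epsilon X^{\frac12+\epsilon}D^{\frac12}.
\]
\end{lem}

\begin{proof}
Write $s(\Lambda)$ for the length of a shortest nonzero vector of a lattice $\Lambda$. For every $R>0$, the number of nonzero vectors of length at most $R$ is $\pi R^2/\det\Lambda+O(R/s(\Lambda))$. Let $\Lambda$ be a root lattice of squarefree index $k$. For $l\ge1$ we have
\begin{equation}\label{eq:sublattice}
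\Lambda\cap l\Z^2=l\Lambda',\qquad (k,l)\Lambda'\subset\Lambda,
\end{equation}
where $\Lambda'\supset\Lambda$ is a root lattice of index $k/(k,l)$. By M\"obius inversion,
\[
\#(\Lambda\cap\cV)=\sum_{l\le B}\mu(l)\left(\frac{\pi X(k,l)}{kl^2}+O\left(\frac{B(k,l)}{l\,s(\Lambda)}\right)\right)
=\frac6\pi X\prod_{p\mid k}\frac1{p+1}+O\left(\frac{\tau(k)B\log B}{s(\Lambda)}\right).
\]
A shortest vector $u$ of $\Lambda$ satisfies $|u|\le2\sqrt D$ and $k\mid F(u)\neq0$, so each $u$ arises from $O(X^\epsilon)$ lattices. Hence the sum of $1/s(\Lambda)$ over all the lattices is $\ll X^\epsilon\sqrt D$.
\end{proof}

Finally, we need a special case of the theorem of de la Bret\`eche and Browning on sums of multiplicative functions over the values of a form.

\begin{lem}\cite{BB}\label{lem:nair}
Suppose that $1\le f(p)\le6$ for all primes $p$. Then, uniformly in $f$,
\[
\sum_{v\in\cV}\prod_{p\mid n(v)}f(p)\ll X\exp\Bigg(\sum_{p\le X}\frac{(f(p)-1)\varrho(p)}p\Bigg).
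\]
\end{lem}

\section{Divisors of a random integer}\label{sec:random}

We group the primes into blocks
\[
\cP_j=\{p : e^j<\log p\le e^{j+1}\},\qquad j_0\le j<J,
\]
where $j_0$ is a large constant depending on $F$, and $J$ is a parameter. For squarefree $m$ composed of primes in these blocks, let
\[
g_0(m)=\prod_{p\mid m}\frac{g(p)}{1-g(p)}.
\]
By \eqref{eq:PIT}, the sums $G_j=\sum_{p\in\cP_j}g_0(p)$ satisfy $G_j=1+O(e^{-2j})$. We take $j_0$ so large that $G_j\ge\frac12$, and that $g(p)\le\frac12$ on all the blocks.

Let $\omega_j(k)$ be the number of distinct prime factors of $k$ in $\cP_j\cup\dots\cup\cP_{J-1}$. We say that $k$ is \emph{$(\theta,\eta,A)$-regular} if
\[
|\omega_j(k)-\theta(J-j)|\le\eta(J-j)+A\qquad\text{for all } j_0\le j\le J.
\]
This section is devoted to the following theorem.

\begin{thm}\label{thm:flat}
There is an absolute constant $0<\eta\le\frac1{100}$ such that, for every $A\ge1$ and uniformly in $J$,
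\[
\sum_m g_0(m)\frac{\Delta(m)^2}{\tau(m)}\ll_A1.
\]
The sum runs over the squarefree $(2,\eta,A)$-regular integers composed of primes in the blocks.
\end{thm}

\subsection{The random model}

Fix nonnegative integers $N_j$, for $j_0\le j<J$, such that
\begin{equation}\label{eq:counts}
|N_j+\dots+N_{J-1}-2(J-j)|\le\eta(J-j)+A\qquad\text{for all } j.
\end{equation}
From each block $\cP_j$ we draw $N_j$ primes independently, choosing $p$ with probability $g_0(p)/G_j$. Let $\nu$ be the convolution of the measures $\frac12(\delta_0+\delta_{\log p})$ over all the primes drawn. When their product $m$ is squarefree, $\nu$ is the distribution of $\log d$ for a uniformly chosen divisor $d$ of $m$, and
\begin{equation}\label{eq:delta-nu}
\frac{\Delta(m)}{\tau(m)}=Q(\nu):=\sup_u\nu\big((u,u+1]\big).
\end{equation}

Fix a real even Schwartz function $\chi$ whose Fourier transform $\widehat\chi(\xi)=\int\chi(u)e^{-i\xi u}du$ equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Put
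\[
\chi_j(u)=e^{-j}\chi(e^{-j}u),\qquad \psi_j=\chi_j-\chi_{j+1}.
\]

\begin{prop}\label{prop:band}
If $\eta$ is a sufficiently small absolute constant, then for $j_0\le j<J$ we have
\[
\E\,\|\nu*\psi_j\|_\infty^2\ll_A e^{-2J}\left(\frac9{10}\right)^{J-j}.
\]
\end{prop}

\subsection{Proof of Proposition \ref{prop:band}}

Put $h=J-j$. In this subsection, $U\preceq V$ means that $U\le C'e^{C\eta h}V$, where $C$ is absolute and $C'$ depends at most on $F$, $A$ and $\eta$. In particular, $h\preceq1$.

Convolution with a probability measure does not increase the supremum norm, so we may discard the primes drawn from the blocks below $\cP_j$. List the others as $p_1,\dots,p_K$ in the order of their blocks, say $p_k\in\cP_{j+r_k}$. The numbers $K$ and $r_k$ are not random, and \eqref{eq:counts} gives
\begin{equation}\label{eq:rk}
r_k=\frac k2+O(\eta h+A),\qquad K=2h+O(\eta h+A),
\end{equation}
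with absolute implied constants. Let $t_k=e^{-j}\log p_k$. By \eqref{eq:PIT}, the distribution function of $t_k$ is $\log t-r_k+O(e^{-2r_k})$ on $[e^{r_k},e^{r_k+1}]$. Hence
\begin{equation}\label{eq:tk}
\sup_t\P(t\le t_k\le t+1)\ll e^{-r_k},\qquad |\E\cos(\xi t_k)|\ll e^{-r_k}\quad(e^{-1}\le|\xi|\le2),
\end{equation}
where the second bound follows by integration by parts. We define random functions by
\[
f_0=\psi_0,\qquad f_k(u)=\frac{f_{k-1}(u)+f_{k-1}(u-t_k)}2.
\]
Then $\|\nu*\psi_j\|_\infty\le e^{-j}\|f_K\|_\infty$. Each $\widehat{f_k}$ is supported in $e^{-1}\le|\xi|\le2$, and so $f_k=f_k*\chi_{-1}$.

\begin{lem}\label{lem:moments}
Let $\lambda=\sqrt e/2$ and $E_q(k)=\E\,\|f_k\|_q^2$. For integers $1\le q\le10$ and $0\le k\le K$, we have
\[
E_q(k)\preceq\lambda^ke^{-k(1-1/q)}.
\]
\end{lem}

\begin{proof}
We begin with $q=2$. By Plancherel's theorem, independence and \eqref{eq:tk},
\[
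E_2(k)=\frac1{2\pi}\int|\widehat{\psi_0}(\xi)|^2\prod_{l\le k}\frac{1+\E\cos(\xi t_l)}2\,d\xi
\ll2^{-k}\exp\Bigg(\sum_{l\le k}\min\left(1,O(e^{-r_l})\right)\Bigg).
\]
By \eqref{eq:rk} the exponential is $\preceq1$. This proves the claim, since $2^{-k}=\lambda^ke^{-k/2}$.

For $q=1$, let $R=e^{k/2}+\sum_{l\le k}e^{r_l+1}$, so that $R\preceq e^{k/2}$. The function $f_k$ is an average of translates of $\psi_0$ by at most $R$. Hence the integral of $|f_k|$ over $|u|>2R$ is $\ll1/R\le e^{-k/2}$. Using the Cauchy--Schwarz inequality on $[-2R,2R]$, we get
\[
E_1(k)\ll R\,E_2(k)+e^{-k}\preceq\lambda^k.
\]

Now let $q\ge3$, and assume the claim for $q-1$. We condition on $f=f_{k-1}$, and write $\E_k$ for the expectation over $t_k$. For $1\le b\le q$, H\"older's inequality gives $|f|^b\ll|f|^b*|\chi_{-1}|$. The first bound in \eqref{eq:tk} then shows that
\[
\E_k|f(u-t_k)|^b\ll e^{-r_k}\|f\|_b^b,
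\]
uniformly in $u$. We expand $(|f(u)|+|f(u-t_k)|)^q$ and integrate, to obtain
\[
\E_k\|f_k\|_q^q\le2^{1-q}\|f\|_q^q+O\Bigg(e^{-r_k}\sum_{b=1}^{q-1}\|f\|_b^b\,\|f\|_{q-b}^{q-b}\Bigg).
\]
Since $b\mapsto\|f\|_b^b$ is log-convex, each term of the sum is at most $\|f\|_1\|f\|_{q-1}^{q-1}$. The function $x^{2/q}$ is concave and subadditive, so
\[
\E_k\|f_k\|_q^2\le4^{-(1-1/q)}\|f\|_q^2+O\left(e^{-2r_k/q}\|f\|_1^{2/q}\|f\|_{q-1}^{2(1-1/q)}\right).
\]
Taking expectations and applying H\"older's inequality, we arrive at
\begin{equation}\label{eq:recursion}
E_q(k)\le4^{-(1-1/q)}E_q(k-1)+O\left(e^{-2r_k/q}E_1(k-1)^{1/q}E_{q-1}(k-1)^{1-1/q}\right).
\end{equation}
By \eqref{eq:rk} and the cases already known, the error term is
\[
\preceq e^{-k/q}\lambda^ke^{-k(q-2)/q}=\lambda^ke^{-k(1-1/q)}.
\]
Moreover, $4^{-(1-1/q)}=(\lambda^2/e)^{1-1/q}\le\lambda e^{-(1-1/q)}$, because $\lambda<1$. Iterating \eqref{eq:recursion} therefore gives the claim with an extra factor $k+1\preceq1$.
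\end{proof}

Since $f_K=f_K*\chi_{-1}$, we have $\|f_K\|_\infty\ll\|f_K\|_{10}$. Lemma \ref{lem:moments} and \eqref{eq:rk} now give
\[
\E\,\|\nu*\psi_j\|_\infty^2\preceq e^{-2j}\left(\lambda e^{-9/10}\right)^{2h}=e^{-2J}\left(\frac{e^{6/5}}4\right)^h.
\]
As $e^{6/5}/4=0.830\ldots$, Proposition \ref{prop:band} follows when $\eta$ is small enough. \qed

\subsection{Proof of Theorem \ref{thm:flat}}

Choose an integrable function $\phi\ge0$ such that $\phi\ge1$ on $[-1,1]$ and $\widehat\phi$ is supported in $[-e^{-j_0},e^{-j_0}]$. Then $\phi=\phi*\chi_{j_0}$, and so
\[
Q(\nu)\le\|\nu*\phi\|_\infty\ll\|\nu*\chi_{j_0}\|_\infty\le\|\chi_J\|_\infty+\sum_{j_0\le j<J}\|\nu*\psi_j\|_\infty.
\]
By Proposition \ref{prop:band} and Minkowski's inequality, $\E\,Q(\nu)^2\ll_Ae^{-2J}$.

A squarefree integer $m$ with $N_j$ prime factors in each $\cP_j$ is the product of the primes drawn with probability $g_0(m)\prod_jN_j!\,G_j^{-N_j}$, and it has $\tau(m)=\prod_j2^{N_j}$. We use \eqref{eq:delta-nu} and sum over the sequences satisfying \eqref{eq:counts}. This gives
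\[
\sum_mg_0(m)\frac{\Delta(m)^2}{\tau(m)}\ll_Ae^{-2J}\sum_{(N_j)}\prod_j\frac{(2G_j)^{N_j}}{N_j!}\le\exp\Bigg(-2J+2\sum_jG_j\Bigg)\ll1,
\]
as required. \qed

\section{Values with a balanced factorization}\label{sec:balanced}

We fix $\eta$ as in Theorem \ref{thm:flat}. Let $A\ge1$ be a constant, to be chosen below in terms of $F$. For $v\in\cV$, let $m_j(v)$ be the product of the distinct prime factors of $n(v)$ in $\cP_{j_0}\cup\dots\cup\cP_{j-1}$, and let $m(v)=m_J(v)$. If $n(v)$ is $(2,\eta,A)$-regular, then it has at most $2+2\eta(J-j)+2A$ prime factors in $\cP_j$. Summing over the blocks, we get
\begin{equation}\label{eq:size}
\log m_j(v)\le C_2(A+J-j)e^j,
\end{equation}
with an absolute constant $C_2\ge1$. We choose $J$ to be the largest integer with
\[
100\,C_2Ae^J\le\log X,
\]
and we put $z=\exp(e^J)$. Then $z\le X^{1/100}$, and also $m(v)\le X^{1/100}$ in the regular case. Every $n(v)$ has $O_A(1)$ distinct prime factors outside the blocks.

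Our aim in this section is the following result.

\begin{thm}\label{thm:balanced}
For a suitable constant $A$ and for $X$ large, let $\cE$ be the set of $v\in\cV$ such that $n(v)$ is $(2,\eta,A)$-regular and $P^+(n(v))\le4C_0X$. Then
\[
\sum_{v\in\cE}\tau(m(v))\gg X\log X.
\]
\end{thm}

By a \emph{factorization} we mean a triple $(v,d,d')$ with $v\in\cV$ and $n(v)=dd'$, where $d\le X$ is squarefree. We need three lemmas, in which the implied constants do not depend on $A$.

\begin{lem}\label{lem:small}
Let $1\le Y\ll X$ and $V\le B$. The number of $v\in\cV$ with $n(v)\le XY$ is $\ll X^{3/4}Y^{1/4}$. The number of factorizations with $|v|\le V$ and $Y/2<d'\le Y$ is
\[
\ll\min\left(V^2,X^{3/4}Y^{1/4}\right)+Y.
\]
\end{lem}

\begin{proof}
Suppose that $n(v)\le XY$. If $F$ is definite, then $|v|\ll X^{3/8}Y^{1/8}$. Otherwise, since $F$ has no repeated factor, $n(v)$ is at least a constant times $|v|^3$ times the distance from $v$ to the nearest real line on which $F$ vanishes. Thus either $|v|\le X^{3/8}Y^{1/8}$, or this distance is $\ll X^{-1/8}Y^{5/8}$. In all cases $v$ lies in one of $O(1)$ convex sets containing the origin, each of area $\ll X^{3/4}Y^{1/4}$. The first claim is now Lemma \ref{lem:convex} with $k=1$. For the second, we apply that lemma with $k=d'$, either to these sets or to the disc of radius $V$, and we sum over $d'$.
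\end{proof}

\begin{lem}\label{lem:many}
For some $D\asymp X$, there are $\gg X$ factorizations with $D<d\le2D$ and $X\ll d'\le4C_0X$.
\end{lem}

\begin{proof}
By \eqref{eq:dedekind}, there are $\gg X$ root lattices $\Lambda$ with squarefree index $k\in(X/4,X/2]$. By Minkowski's theorem, a shortest vector of $\Lambda$ has length at most $B$. Write it as $lv$, with $v$ primitive and $l\ge1$. By \eqref{eq:sublattice} we have $(k,l)v\in\Lambda$, so $l\mid k$ by minimality, and $d=k/l$ divides $n(v)$. We obtain a factorization with
\[
|v|\le\frac Bl,\qquad \frac X{4l}<d\le\frac X{2l},\qquad d'\le\frac{4C_0X}{l^3}.
\]
For a given $l$, each factorization comes from at most $\varrho(l)$ lattices. Summing Lemma \ref{lem:small} over dyadic $Y$, we see that there are $\ll Xl^{-2}\log2l$ such factorizations. The series $\sum_l\varrho(l)l^{-2}\log2l$ converges, so at least half of the lattices have $l\ll1$. Hence a single $l\ll1$ yields $\gg X$ factorizations, and we take $D=X/(4l)$. By Lemma \ref{lem:small} again, only $O(\kappa^{1/4}X)$ of them have $d'\le\kappa X$. We discard these, for a small constant $\kappa>0$.
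\end{proof}

\begin{lem}\label{lem:regular}
Let $Y\asymp X$. The sum of $\varrho(k)$ over the integers $k\le Y$ that are not $(1,\eta/5,A/5)$-regular is $\ll Xe^{-\eta A/50}$.
\end{lem}

\begin{proof}
Let $s=\pm\eta/10$ and $h=J-j$. By \eqref{eq:HT} and \eqref{eq:PIT},
\[
\sum_{k\le Y}\varrho(k)e^{s(\omega_j(k)-h)}\ll Xe^{(e^s-1-s)h}\le Xe^{s^2h}.
\]
Thus the integers that fail the condition at $j$ contribute $\ll X\exp(-\eta^2h/100-\eta A/50)$. It remains to sum over $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:balanced}]
We start with the factorizations of Lemma \ref{lem:many}. By Lemma \ref{lem:convex}, a given integer $k\asymp X$ occurs in $O(\varrho(k))$ of them, either as $d$ or as $d'$. By Lemma \ref{lem:regular}, we can fix $A$ so large that, in $\gg X$ of them, both $d$ and $d'$ are $(1,\eta/5,A/5)$-regular. From now on implied constants may depend on $A$, and so $\log z\asymp\log X$.

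Each $v$ occurs in at most $2^{\omega(n(v))}\ll2^{(2+\eta)J}\ll(\log X)^2$ of these factorizations. By Lemma \ref{lem:convex}, only $O(X/(\log X)^3)$ vectors have $p^2\mid n(v)$ for some prime $(\log X)^3<p\le z$. We discard these vectors, and $\gg X$ factorizations remain.

We claim that $v\in\cE$ for each remaining factorization. The bound on $P^+(n(v))$ is clear. Let $j_1$ be the least integer with $e^{j_1}\ge3\log\log X$. For $j\ge j_1$ we have $\omega_j(n(v))=\omega_j(d)+\omega_j(d')$. For $j<j_1$, the two sides differ by at most
\[
\omega_j(d)-\omega_{j_1}(d)\le j_1+\frac25\big(\eta(J-j)+A\big)\le\frac35\big(\eta(J-j)+A\big),
\]
since $j_1=o(J)$. Hence $n(v)$ is $(2,\eta,A)$-regular, which proves the claim.

The number of squarefree divisors of $n(v)$ in $(D,2D]$ is $\ll\Delta(m(v))$, because $n(v)$ has $O(1)$ prime factors outside the blocks. Therefore
\begin{equation}\label{eq:first}
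\sum_{v\in\cE}\Delta(m(v))\gg X.
\end{equation}

Now let $m\le X^{1/100}$ be squarefree and composed of primes in the blocks. We sift the vectors with $m\mid n(v)$ by the other primes in the blocks, using Selberg's sieve \cite{HR} with level $z^2$. By Lemma \ref{lem:level}, the remainder terms add up to $O(X^{3/5})$. This gives
\[
\#\{v\in\cV : m(v)=m\}\ll\frac{X\,g_0(m)}{\log X}.
\]
(If $g_0(m)=0$, the set is empty. Otherwise the right side exceeds $X^{9/10}$ and absorbs the remainder.) Theorem \ref{thm:flat} then yields
\begin{equation}\label{eq:second}
\sum_{v\in\cE}\frac{\Delta(m(v))^2}{\tau(m(v))}\ll\frac X{\log X}.
\end{equation}
The theorem follows from \eqref{eq:first}, \eqref{eq:second} and the Cauchy--Schwarz inequality.
\end{proof}

\section{Large and small values of $P^+(F(v))$}\label{sec:extreme}

We now carry out Chebyshev's argument with a weight. Let $\delta>0$ be small. In this section $X$ is large in terms of $\delta$, and the implied constants do not depend on $\delta$ until we fix it at the end. We define
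\[
w(v)=\#\{k\le X^\delta : k\text{ squarefree},\ k\mid n(v)\},\qquad w(\cS)=\sum_{v\in\cS}w(v).
\]
By Lemma \ref{lem:level} and \eqref{eq:dedekind}, the total weight is
\[
W:=w(\cV)\sim\frac6\pi X\sum_{k\le X^\delta}\mu^2(k)g(k)\asymp\delta X\log X.
\]
The weight uses up part of the level of distribution, so we lose control of the primes just below $X$. The next two propositions show that this loss is smaller than the gain from $\cE$.

\begin{prop}\label{prop:gain}
We have $w(\cE)\gg\delta^{2/5}W$.
\end{prop}

\begin{proof}
By \eqref{eq:size}, there is an index $j$ with $J-j=\log(1/\delta)+\log\log(1/\delta)+O(1)$ such that $m_j(v)\le X^\delta$ for all $v\in\cE$. For these $v$, regularity gives
\[
w(v)\ge\tau(m_j(v))\ge2^{-(2+\eta)(J-j)-A}\,\tau(m(v))\gg\delta^{7/5}\tau(m(v)),
\]
since $(2+\eta)\log2<7/5$. We conclude by Theorem \ref{thm:balanced}.
\end{proof}

\begin{prop}\label{prop:loss}
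Let $\cB$ be the set of $v\in\cV$ for which at least one of the following holds:
\begin{enumerate}
\item[(i)] $n(v)\le X^{2-\delta}$;
\item[(ii)] $n(v)/\rad(n(v))\ge X^\delta$;
\item[(iii)] $n(v)$ has a prime factor in $(X^{1-2\delta},4C_0X]$.
\end{enumerate}
Then $w(\cB)\ll\delta^{4/9}\log(1/\delta)\,W$.
\end{prop}

\begin{proof}
We use H\"older's inequality with exponents $9/4$ and $9/5$, and the fact that
\[
\tfrac59\left(2^{9/5}-1\right)<1.38.
\]
Since $w(v)\le2^{\omega(n(v))}$, Lemma \ref{lem:nair} shows that a set $\cS$ of $O(X(\log X)^{-9/10})$ vectors has
\[
w(\cS)\le|\cS|^{4/9}\Bigg(\sum_{v\in\cV}2^{9\omega(n(v))/5}\Bigg)^{5/9}\ll X(\log X)^{0.98}=o(W).
\]
We call such sets negligible.

Condition (i) defines a negligible set, by Lemma \ref{lem:small}. So does (ii), because Lemma \ref{lem:convex} gives
\[
\sum_{v\in\cV}\log\frac{n(v)}{\rad(n(v))}\ll\sum_{\substack{p^a\le C_0X^2\\ a\ge2}}\left(\frac X{p^a}+1\right)\log p\ll X.
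\]
Put $u_0=(\log X)^{-9/10}$. By the same lemma, the vectors for which $n(v)$ has a prime factor in $(X^{1-2u_0},4C_0X]$ form a negligible set.

It remains to treat the sets
\[
\cS_u=\{v\in\cV : n(v)\text{ has a prime factor in }(X^{1-2u},X^{1-u}]\}
\]
for $u=\delta,\delta/2,\delta/4,\dots$ with $u\ge u_0$. Put $y=X^{u/\log(1/u)}$, so that $y\le X^\delta$. Let $a(v)$ be the product of the distinct prime factors of $n(v)$ up to $y$, and let $b(v)$ be the product of those in $(y,X^\delta]$. Then $w(v)\le\tau(a(v))\tau(b(v))$.

If $a(v)\le X^u$, then $kp\le X$ for every $k\mid a(v)$ and every $p\le X^{1-u}$. Hence Lemma \ref{lem:convex} gives
\[
\sum_{\substack{v\in\cS_u\\ a(v)\le X^u}}\tau(a(v))\ll X\Bigg(\sum_{X^{1-2u}<p\le X^{1-u}}\frac{\varrho(p)}p\Bigg)\prod_{p\le y}\left(1+\frac{\varrho(p)}p\right)\ll uX\log y.
\]
If $a(v)>X^u$, then $u\,a(v)^{1/\log y}>1$. Lemma \ref{lem:nair}, with $f(p)=2p^{1/\log y}$ for $p\le y$ and $f(p)=1$ otherwise, shows that these vectors also contribute $\ll uX\log y$. Thus
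\[
\sum_{v\in\cS_u}\tau(a(v))\ll uX\log y.
\]
We now apply H\"older's inequality with respect to the weight $\tau(a(v))$, and use Lemma \ref{lem:nair} once more:
\begin{align*}
w(\cS_u)&\le\Bigg(\sum_{v\in\cS_u}\tau(a(v))\Bigg)^{4/9}\Bigg(\sum_{v\in\cV}\tau(a(v))\,\tau(b(v))^{9/5}\Bigg)^{5/9}\\
&\ll u^{4/9}X\log y\left(\frac{\delta\log X}{\log y}\right)^{1.38}
\ll u^{4/9}\left(\frac{\delta\log(1/u)}u\right)^{0.38}W.
\end{align*}
Since $4/9>0.38$, the sum over $u$ is $\ll\delta^{4/9}\log(1/\delta)\,W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\cL$ be the set of $v\in\cV$ with $P^+(n(v))>X^{1+\delta}$, and let
\[
S(v)=\sum_{\substack{p\mid n(v)\\ p\le X^{1-2\delta}}}\log p.
\]
We first bound $\sum_vw(v)S(v)$ from above by opening both sums. For each $k$ in the definition of $w$, the primes dividing $k$ contribute at most $\delta\log X$ to $S(v)$. The other primes give squarefree moduli $kp\le X^{1-\delta}$, each occurring $O(\log X)$ times, to which Lemma \ref{lem:level} applies. Since $\sum_{p\le Y}g(p)\log p\sim\log Y$, we obtain
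\begin{equation}\label{eq:chebyshev}
\sum_{v\in\cV}w(v)S(v)\le\big(\delta+(1-2\delta)+o(1)\big)W\log X\le W\log X.
\end{equation}

Now suppose that $v\notin\cB\cup\cL$. Then $\rad(n(v))\ge X^{2-2\delta}$. Any prime factor of $n(v)$ that is not counted in $S(v)$ lies in $(4C_0X,X^{1+\delta}]$. There is at most one such prime, since $n(v)\le C_0X^2$, and there is none if $v\in\cE$. Hence
\[
S(v)\ge\big(1-3\delta+\mathbf 1_{\cE}(v)\big)\log X.
\]
Comparing with \eqref{eq:chebyshev}, we find that
\[
2w(\cL)\ge w(\cE)-2w(\cB)-3\delta W.
\]
Since $2/5<4/9$, Propositions \ref{prop:gain} and \ref{prop:loss} allow us to fix $\delta=\delta(F)>0$ so small that
\[
w(\cL)\gg X\log X\qquad\text{and}\qquad w(\cE\setminus\cB)\gg X\log X.
\]
We have $w(v)\le\tau(n(v))$, and $P^+(n(v))\le X^{1-2\delta}$ for $v\in\cE\setminus\cB$. This proves \eqref{eq:large} and \eqref{eq:small} with $c=2\delta$.

Finally, let $\cS$ be either $\cL$ or $\cE\setminus\cB$, and let $1<r\le2$. By H\"older's inequality and Lemma \ref{lem:nair},
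\[
X\log X\ll|\cS|^{1-1/r}\left(X(\log X)^{2^r-1}\right)^{1/r},
\]
so that $|\cS|\gg_rX(\log X)^{-(2^r-1-r)/(r-1)}$. The exponent of $\log X$ tends to $1-\log4$ as $r\to1$, which gives the last assertion.
\end{proof}

\end{document}
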